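# In each dimension, almost all irreducible locally symmetric varieties are of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the quotients of $n$-dimensional bounded symmetric domains by irreducible lattices, required to be congruence lattices when the domain is a ball. We prove that all but finitely many of them have a birational canonical map and satisfy the strong Green–Griffiths–Lang conjecture. Torsion and cusps are allowed, and the commensurability class may vary. In particular, only finitely many moduli spaces of polarized abelian varieties of dimension at least two, or of the Kummer surfaces of polarized abelian surfaces, are not of general type.

## 1. Introduction

Hulek, Nieto and Sankaran [HNS] study $(1,3)$-polarized abelian surfaces with level-2 structure through Nieto's quintic, which parametrizes their Kummer surfaces. This moduli space is birational to a Calabi–Yau threefold [BN]. A basic question is whether such examples are sporadic: as the polarization, the level and the group vary, do only finitely many modular varieties fail to be of general type? We answer this in every dimension.

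Let $D$ be a bounded symmetric domain and $G$ the identity component of $\operatorname{Aut}(D)$. A lattice $\Gamma\subset \operatorname{Aut}(D)$ is called irreducible, or arithmetic, if $\Gamma\cap G$ is. For arithmetic $\Gamma$, the quotient $X_\Gamma=\Gamma\backslash D$ is quasi-projective. Call $\Gamma$ **non-exceptional** if $X_\Gamma$ has a smooth projective model $Y$, with a proper Zariski closed subset $Z$, such that:

* **(a)** $|K_Y|$ defines a birational map. In particular $Y$ is of general type.
* **(b)** Every irreducible subvariety of $Y$ not contained in $Z$ is of general type.
* **(c)** $Y$ is Kobayashi hyperbolic modulo $Z$. In particular $Z$ contains every nonconstant entire curve.

These are statements about the underlying variety, with no orbifold or logarithmic structure.

**Theorem A.** *Fix $n\ge1$. Consider the pairs $(D,\Gamma)$ where $\dim D=n$ and $\Gamma\subset\operatorname{Aut}(D)$ is an irreducible lattice, assumed to be a congruence arithmetic lattice if $D$ is a ball. Up to isomorphism of pairs, all but finitely many are non-exceptional.*

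In rank at least two, $\Gamma$ is arithmetic by Margulis's theorem. "Congruence" is meant as in [FHR] and includes all maximal arithmetic lattices.

Neither hypothesis can be dropped. The product of the $j$-line with any variety is uniruled. The group $\mathrm{PSL}_2(\mathbb Z)$ has infinitely many finite-index subgroups of genus zero. Hirzebruch's ball quotient birational to an abelian surface [Hir] has infinitely many covers with the same property.

**Corollary B.**

1. *Let $\mathcal A_t$ be the moduli space of $(1,t)$-polarized abelian surfaces and $\mathcal A_t^*$ the moduli space of their Kummer surfaces [GH]. Both satisfy (a)–(c) for all large $t$.*
2. *Only finitely many conjugacy classes of lattices in $\mathrm{PSp}_4(\mathbb R)$ give a Siegel threefold that is not of general type. In particular, only finitely many give one that is birationally Calabi–Yau.*
3. *Among the moduli spaces of abelian varieties of all dimensions $g\ge2$ and all polarization types $(1,d_2,\dots,d_g)$, only finitely many are not of general type.*
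4. *Up to scaling, only finitely many integral lattices $\Lambda$ of signature $(2,n)$, over all $n\geq3$, have $\mathrm O^+(\Lambda)\backslash D$ not of general type.*

Theorem A follows from a geometric criterion. Call $x\in D$ **$R$-thick** for $\Gamma$ if $d(x,\gamma x)>2R$ for all $\gamma\in\Gamma\setminus\{1\}$. Let $\theta_\Gamma(R)$ be the proportion of the volume of $X_\Gamma$ that is not $R$-thick. A sequence of lattices $\Gamma_j$ is **BS-convergent** (Benjamini–Schramm convergent to $D$) if $\theta_{\Gamma_j}(R)\to0$ for every $R$. Let $\omega$ be the Bergman metric, so that $\operatorname{Ric}\omega=-\omega$, and put
$$\mathrm v(\Gamma)=\int_{X_\Gamma}(\omega/2\pi)^n .$$

**Theorem C.** *Let $\Gamma_j\subset\operatorname{Aut}(D)$ be a BS-convergent sequence of irreducible arithmetic lattices. Then $\Gamma_j$ is non-exceptional for all large $j$. The smooth projective models $Y_j$ satisfy*
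$$\frac{\operatorname{vol}(K_{Y_j})}{\mathrm v(\Gamma_j)}\to1,\qquad \liminf_j\frac{p_g(Y_j)}{\operatorname{vol}(X_{\Gamma_j})}\ge b_D ,$$
*where $b_D>0$ is the constant density of the Bergman kernel of $D$ with respect to the invariant volume.*

### Previous results

* **Curves.** Finiteness is known in dimension one; see [LMR].
* **Siegel threefolds.** Borisov [Bor] proved that only finitely many finite-index subgroups of the fixed group $\mathrm{Sp}_4(\mathbb Z)$ give quotients not of general type. The space $\mathcal A_t$ is of general type for large primes $t$ [San, Erd] and for $t=p^2$ with $p\ge 11$ prime [GS]. It has $p_g>0$ for $t>36$ [Gri]. I know of no earlier proof of general type for all large $t$, for either $\mathcal A_t$ or $\mathcal A_t^*$.
* **Families of large dimension.** Tai [Tai] proved general type for all polarizations when $g\ge16$. Horinaga and Maeda [HM1, HM2] added $g=12$ and several unitary and quaternionic families. Ma [Ma] proved Corollary B(4) for $n\geq21$ and $n=17$. Tsuyumine [Tsu] proved finiteness for the classical Hilbert modular varieties.
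* **Hyperbolicity.** Properties (b) and (c) were known at sufficiently high level [Nad, Bru, Cad]. The Green–Griffiths–Lang conjecture was known for all but finitely many classical Hilbert modular varieties [RT, CRT].
* **Bergman kernels.** Their convergence in towers of coverings goes back to Kazhdan; see [Yeu] for quasi-projective towers. Limit multiplicities under BS-convergence are treated in [ABB] for uniformly discrete sequences. The difficulty for non-uniform lattices is discussed in the introduction of [FHR].

Theorem A covers all domains and all their rational forms at once. It is not effective, and it does not bound the dimension of the exceptions.

### Method

The usual approach needs a cusp form of low weight and separate analyses of the branch divisor and the singularities. We use only square-integrable holomorphic $n$-forms, which extend to every smooth model.

BS-convergence supplies many approximately holomorphic $n$-forms. The obstruction to correcting them is the small spectrum of the Laplacian on $(n-1,0)$-forms, which could concentrate in the collapsed part of $X_\Gamma$. The main new estimate, Proposition 3.5, rules this out uniformly in $\Gamma$. Its proof combines the Donnelly–Fefferman and Gromov integration by parts [DF, Gro] with convex functions of Kempf–Ness type attached to the short elements of $\Gamma$.

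Sections 4 and 5 deduce convergence of Bergman kernels and property (a). Section 6 applies Diskant's inequality to Wronskians of canonical forms to obtain (b) and (c). Sections 7 and 8 prove Theorem A and Corollary B.

Theorem A uses the preprints [FHR, MY] only when $D$ is a ball or is reducible. Corollary B and Theorem C do not use them.

## 2. Conventions

Write $D\subset\mathbb C^n$, $A=\operatorname{Aut}(D)$ and $\mathfrak g=\operatorname{Lie}G=\bigoplus_i\mathfrak g_i$, with each $\mathfrak g_i$ simple. The group $A$ acts faithfully on $\mathfrak g$, and $A/G$ is finite.

A point $x\in D$ determines a Cartan decomposition $\mathfrak g=\mathfrak k_x\oplus\mathfrak p_x$ with $\mathfrak p_x=T_xD$. It also determines a grading
$$\mathfrak g_{\mathbb C}=\mathfrak p_x^-\oplus\mathfrak k_{x,\mathbb C}\oplus\mathfrak p_x^+,\qquad \mathfrak p_x^+=T_x^{1,0}D.$$
The Killing form twisted by the Cartan involution gives a Euclidean norm $|\cdot|_x$ on $\mathfrak g$ and on its exterior powers. Elements of $\mathfrak p_x$ act self-adjointly for this norm. For some $c=c(D)$,
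$$|\operatorname{Ad}(g)\zeta|_{gx}=|\zeta|_x,\qquad |\zeta|_y\le e^{c\,d(x,y)}|\zeta|_x\qquad(g\in A,\ \zeta\in\mathfrak g).\tag{2.1}$$
Fix $o\in D$. To *centre $\Gamma$ at $x$* means to conjugate it by an element of $G$ taking $x$ to $o$.

We use irreducibility of $\Gamma$ through the following standard property [Rag, Ch. V].

> **(I)** Every nontrivial element of $\Gamma\cap G$ has a nontrivial component in each simple factor of $G$.

Forms on $X=\Gamma\backslash D$ are $\Gamma$-invariant forms on $D$, integrated over a fundamental domain. For an invariant function $f\ge0$, unfolding gives
$$\int_X\Big(\int_{B(x,r)}f\Big)dx=\operatorname{vol}B(o,r)\int_Xf, \tag{2.2}$$
where the balls are taken in $D$.

By the Kähler identities, $\Box=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial=\partial\partial^*+\partial^*\partial$. Thus a compactly supported Lipschitz $(p,0)$-form $v$ on $X$ satisfies
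$$\mathcal E(v):=\|\bar\partial v\|^2=\|\partial v\|^2+\|\partial^*v\|^2 .\tag{2.3}$$
The operators $\Box$ and $\partial+\partial^*$ are essentially self-adjoint, and the kernel of $\Box$ on $L^2$ forms of type $(p,0)$ consists of the holomorphic ones. These are standard facts on complete manifolds. They apply to lattices with torsion by taking invariants on a finite Galois manifold cover.

In Sections 3 and 4, constants depend only on $D$ unless indicated otherwise.

## 3. A spectral gap on the collapsed part

Let $\mathcal G$ be the compact space of tuples $\mathfrak h=(\mathfrak h_i)$ of linear subspaces with $0\ne\mathfrak h_i\subsetneq\mathfrak g_i$. Choose a generator $w_i$ of the top exterior power of $\mathfrak h_i$, and put
$$\varphi_{\mathfrak h}(x)=\sum_i\log|w_i|_x^2,\qquad \beta_{\mathfrak h}=i\partial\bar\partial\varphi_{\mathfrak h}.$$
The forms $d\varphi_{\mathfrak h}$ and $\beta_{\mathfrak h}$ do not depend on the choice of the $w_i$. They depend continuously and $A$-equivariantly on $\mathfrak h$.

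Let $\mathfrak s\subset\mathfrak g$ be the subalgebra of elements whose adjoint action preserves every $\mathfrak h_i$. It contains no $\mathfrak g_i$, and hence no nonzero ideal of $\mathfrak g$.

**Lemma 3.1.** *We have $|d\varphi_{\mathfrak h}|\le C$ and $\beta_{\mathfrak h}\ge0$. Every null vector $\xi\in\mathfrak p_x^+$ of $\beta_{\mathfrak h}$ lies in $\mathfrak s_{\mathbb C}$.*

*Proof.* Let $\eta\in\mathfrak p_x$, and decompose $w_i=\sum_a w_{i,a}$ into orthogonal eigenvectors of $\eta$ with eigenvalues $a$. Then $|a|\le C|\eta|$. Along the geodesic $\exp(t\eta)x$,
$$\varphi_{\mathfrak h}=\sum_i\log\sum_a e^{-2ta}|w_{i,a}|_x^2 .$$
The first derivative is bounded by $C|\eta|$. The second derivative is nonnegative. It vanishes only if every $w_i$ is an eigenvector, that is, only if $\eta\in\mathfrak s$.

Since the metric is Kähler, the Levi form at $\xi=\eta-iJ\eta$ is a positive multiple of
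$$\operatorname{Hess}\varphi_{\mathfrak h}(\eta,\eta)+\operatorname{Hess}\varphi_{\mathfrak h}(J\eta,J\eta).$$
The lemma follows. ∎

The form $\beta_{\mathfrak h}$ may be degenerate everywhere. The next lemma replaces strict positivity.

**Lemma 3.2.** *Let $\xi$ be a holomorphic vector field on an open subset of $D$ that is everywhere null for $\beta_{\mathfrak h}$. Then $\xi=0$.*

*Proof.* By Lemma 3.1, $\xi$ is a function with values in the fixed vector space $\mathfrak s_{\mathbb C}$. Parallel transport along $\exp(t\eta)x$ is $\operatorname{Ad}\exp(t\eta)$. So the derivative of this function in the direction $\eta\in\mathfrak p_x$ is $\nabla_\eta\xi+[\eta,\xi(x)]$. Extend this formula complex linearly and take $\eta\in\mathfrak p_x^-$. Holomorphy gives $\nabla_\eta\xi=0$, so
$$[\mathfrak p_x^-,\xi(x)]\subset\mathfrak s_{\mathbb C}.\tag{3.1}$$

Fix $x$ and omit it from the notation. Consider the graded subalgebra
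$$\mathfrak q=(\mathfrak s_{\mathbb C}\cap\mathfrak p^-)\oplus(\mathfrak s_{\mathbb C}\cap\mathfrak k_{\mathbb C})\oplus(\mathfrak s_{\mathbb C}\cap\mathfrak p^+).$$
It is stable under complex conjugation and the Cartan involution, so the Killing form is nondegenerate on it. Its orthogonal complement $\mathfrak m=\mathfrak m^-\oplus\mathfrak m^0\oplus\mathfrak m^+$ is graded and satisfies $[\mathfrak q,\mathfrak m]\subset\mathfrak m$.

The element $\xi\in\mathfrak q$ centralizes $\mathfrak m$:

* $[\xi,\mathfrak m^+]=0$, because $\mathfrak p^+$ is abelian.
* $[\xi,\mathfrak m^-]\subset\mathfrak m\cap\mathfrak q=0$, by (3.1).
* $[\xi,\mathfrak m^0]\subset\mathfrak m^+$ is orthogonal to $\mathfrak m^-$, by the previous line and invariance of the Killing form. That form pairs $\mathfrak m^+$ and $\mathfrak m^-$ perfectly, so $[\xi,\mathfrak m^0]=0$.

The centralizer of $\mathfrak m$ in $\mathfrak q$ is normalized by $\mathfrak q$ and commutes with $\mathfrak m$. It is therefore an ideal of $\mathfrak g_{\mathbb C}$. It is stable under conjugation and lies in $\mathfrak s_{\mathbb C}$, so it is zero. Hence $\xi(x)=0$. ∎

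For an $(n-1,0)$-form $v$ and a $(1,1)$-form $\beta\ge0$, define the function $\beta[v]\geq0$ by
$$\beta\wedge i^{(n-1)^2}v\wedge\bar v=\beta[v]\,d\mathrm{vol}.$$
Write $v=\iota_\xi dz$, where $dz=dz_1\wedge\dots\wedge dz_n$. Then $\beta[v]$ vanishes exactly where $\xi$ is null for $\beta$.

**Lemma 3.3.** *There is a constant $C_0$ with the following property. Let $\Gamma\subset A$ be discrete, let $U\subset D$ be open and invariant, and let $\mathfrak h:U\to\mathcal G$ be locally constant and equivariant. Let $v$ be a compactly supported Lipschitz $(n-1,0)$-form on $\Gamma\backslash D$ such that $U$ contains the $3$-neighbourhood of its support. Then*
$$\|v\|^2\le C_0\,\mathcal E(v).$$

*Proof.* We first show that for each $\epsilon>0$ there is $C_\epsilon$ such that
$$\int_{B(x,1)}|u|^2\le\epsilon\int_{B(x,2)}|u|^2+C_\epsilon\int_{B(x,2)}\big(\beta_{\mathfrak h}[u]+|\bar\partial u|^2\big)\tag{3.2}$$
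for all $x\in D$, all $\mathfrak h\in\mathcal G$ and all Lipschitz $(n-1,0)$-forms $u$ on $B(x,2)$.

We may take $x=o$. If (3.2) fails, there are $\mathfrak h_l\to\mathfrak h$ in $\mathcal G$ and forms $u_l$ with
$$\int_{B(o,1)}|u_l|^2=1,\qquad \int_{B(o,2)}|u_l|^2\le\epsilon^{-1},\qquad \int_{B(o,2)}\big(\beta_{\mathfrak h_l}[u_l]+|\bar\partial u_l|^2\big)\to0 .$$
The interior estimate for $\bar\partial$ bounds $u_l$ in $H^1_{\rm loc}(B(o,2))$. By Rellich's theorem, a subsequence converges in $L^2_{\rm loc}$ to a nonzero holomorphic form $u$ with $\beta_{\mathfrak h}[u]=0$. This contradicts Lemma 3.2.

Now let $v$ be as in the statement. The forms $i\bar\partial\varphi_{\mathfrak h}$ define a $\Gamma$-invariant form $\alpha$ on $U$ with $|\alpha|\le C$. Put $\beta=d\alpha$, and extend $\beta[v]$ by zero outside $U$. By Stokes' theorem and (2.3),
$$\int_{\Gamma\backslash D}\beta[v]\le C\|v\|\,\|dv\|\le C\|v\|\,\mathcal E(v)^{1/2}.$$

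If $B(x,1)$ meets the support of $v$, then $B(x,2)\subset U$ and $\mathfrak h$ is constant on it, so (3.2) applies. Otherwise the left side of (3.2) is zero. Integrate over $x$ using (2.2), with $\epsilon=\operatorname{vol}B(o,1)/(2\operatorname{vol}B(o,2))$. This gives
$$\|v\|^2\le C\big(\|v\|\,\mathcal E(v)^{1/2}+\mathcal E(v)\big),$$
which proves the lemma. ∎

Take $\Gamma$ trivial and $\mathfrak h$ constant, and apply the lemma to cutoffs of a holomorphic form. This recovers a known fact:
$$D\text{ carries no nonzero }L^2\text{ holomorphic }(n-1)\text{-form}.\tag{3.3}$$

Now let $\Gamma$ be an irreducible lattice. Put
$$S(x,r)=\operatorname{span}\{\zeta\in\mathfrak g:\ \exp\zeta\in\Gamma,\ |\zeta|_x\le r\}.$$

**Lemma 3.4.** *There is $r_0=r_0(D)>0$ such that, whenever $r\le r_0$ and $S(x,r)\neq0$, the projections of $S(x,r)$ to the $\mathfrak g_i$ form an element of $\mathcal G$.*

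*Proof.* Centre $\Gamma$ at $x$. By the Zassenhaus lemma [Rag, Theorem 8.16], $G$ has an identity neighbourhood whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Choose $r_0$ so that $\exp$ maps $\{|\zeta|_o\le r_0\}$ injectively into this neighbourhood. Shrink it so that, on this ball, $\operatorname{ad}\zeta$ is given by the logarithm series of $\operatorname{Ad}\exp\zeta$.

Let $\mathfrak n$ be the Lie algebra of the nilpotent subgroup attached to $\Gamma\cap G$. By (I), the projections of $S(x,r)$ and of $\mathfrak n$ to each $\mathfrak g_i$ are nonzero. The projection $\mathfrak n_i$ is nonzero and nilpotent, so its normalizer in the simple algebra $\mathfrak g_i$ is proper.

For each generator $\zeta$ of $S(x,r)$, the operator $\operatorname{Ad}\exp\zeta$ preserves $\mathfrak n$, and hence so does $\operatorname{ad}\zeta$. The projection of $S(x,r)$ to $\mathfrak g_i$ therefore lies in that proper normalizer. ∎

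Let $N=\dim\mathfrak g$. For $1\le k\le N$ define the truncated successive minima
$$\lambda_k(x)=\min\big(r_0,\ \inf\{r:\dim S(x,r)\ge k\}\big).$$
They are positive and $\Gamma$-invariant, and $\lambda_1\le\dots\le\lambda_N=r_0$ by Lemma 3.4. By (2.1), each $\log\lambda_k$ is $c$-Lipschitz. Put $X^\delta=\{\lambda_1\ge\delta\}\subset X=X_\Gamma$.

**Proposition 3.5.** *There are $\delta>0$ and $C_1$, depending only on $D$, such that for every irreducible lattice $\Gamma$ and every $(n-1,0)$-form $v$ in the form domain of $\Box$,*
$$\|v\|^2\le C_1\,\mathcal E(v)+2\int_{X^\delta}|v|^2 .$$

*Proof.* By density we may assume $v$ is smooth and compactly supported. For $k<N$ put $a_k=\log(\lambda_{k+1}/\lambda_k)$ and $U_k=\{a_k>0\}$.

For $x\in U_k$ and $\lambda_k(x)<r<\lambda_{k+1}(x)$, the space $S(x,r)$ has dimension $k$ and does not depend on $r$. By (2.1) it is locally constant and equivariant in $x$. By Lemma 3.4 its projections define a locally constant equivariant map $U_k\to\mathcal G$.

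For $T>6c$ let
$$\chi_k=\min\big(1,\max(0,\,a_k/T-1)\big).$$
This function is $(2c/T)$-Lipschitz, and the $3$-neighbourhood of its support lies in $U_k$.

Put $\delta=r_0e^{-2NT}$. Outside $X^\delta$ we have $\sum_k a_k>2NT$, so some $\chi_k$ equals $1$. Lemma 3.3 gives
$$\int_{X\setminus X^\delta}|v|^2\le\sum_k\|\chi_kv\|^2\le C_0\sum_k\mathcal E(\chi_kv)\le C\big(\mathcal E(v)+T^{-2}\|v\|^2\big),$$
with $C$ independent of $T$. Choose $T$ so that $CT^{-2}\le1/2$. ∎

## 4. Convergence of Bergman kernels

Let $\Gamma_j$ be a BS-convergent sequence of irreducible lattices, and write $X_j=X_{\Gamma_j}$. Choose $R_j\to\infty$ with $\theta_{\Gamma_j}(R_j)\to0$, and put $t_j=1/R_j$. Consider the following spectral subspaces of $\Box$ on $X_j$:

* $H_j$, the $L^2$ holomorphic $n$-forms;
* $V_j$, the $(n-1,0)$-forms with spectrum in $[0,t_j]$;
* $V_j'$, the $(n,0)$-forms with spectrum in $(0,t_j]$.

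The *density* of such a space is the function $\sum_l|v_l(x)|^2$, where $(v_l)$ is an orthonormal basis. Its integral is the dimension, which we do not assume to be finite.

**Lemma 4.1.** $\dim V_j'\le\dim V_j=o(\operatorname{vol}X_j)$.

*Proof.* The operator $\partial+\partial^*$ commutes with the spectral projections of its square $\Box$. On $(n,0)$-forms it equals $\partial^*$, and $\|\partial^*u\|^2=\langle\Box u,u\rangle$. So it embeds $V_j'$ in $V_j$.

Let $e_j$ be the density of $V_j$. Since the bundle of $(n-1,0)$-forms has rank $n$,
$$e_j(x)\le n\sup\{|v(x)|^2: v\in V_j,\ \|v\|=1\}.$$
Assume $t_j\le\min(1,1/(2C_1))$. A unit vector $v\in V_j$ has $\|\Box^kv\|\le1$ for all $k$. Elliptic estimates on $D$ give
$$|v(x)|^2\le C\sum_{k=0}^n\int_{B(x,1)}|\Box^kv|^2\le C\,\#\{\gamma\in\Gamma_j:d(x,\gamma x)\le2\}.$$
If $x\in X_j^\delta$, then $\Gamma_j$ centred at $x$ meets the fixed identity neighbourhood $\exp\{|\zeta|_o<\delta\}$ trivially. The last cardinality is then bounded in terms of $D$. Thus $e_j\le C$ on $X_j^\delta$.

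Let $m_j$ be the supremum of $e_j$ over the $R_j$-thick points. We claim that $m_j\to0$. Otherwise, after centring and passing to a subsequence, $o$ is $R_j$-thick and there are unit vectors $v_j\in V_j$ with $|v_j(o)|$ bounded below. The balls $B(o,R_j)$ embed in $X_j$. By elliptic estimates, a subsequence converges smoothly on compact subsets of $D$ to a nonzero form of $L^2$ norm at most $1$. The limit is holomorphic, since $\mathcal E(v_j)\le t_j\to0$. This contradicts (3.3).

Finally, Proposition 3.5 gives $\|v\|^2\le4\int_{X_j^\delta}|v|^2$ for $v\in V_j$. Summing over an orthonormal basis,
$$\dim V_j\le4\int_{X_j^\delta}e_j\le4\big(m_j+C\theta_{\Gamma_j}(R_j)\big)\operatorname{vol}X_j .\qquad ∎$$

Write an orthonormal basis of $H_j$ as $\sigma_l=a_l(z)\,dz$, and put
$$\mathcal K_j(z,w)=\sum_la_l(z)\overline{a_l(w)}.$$
Let $H_D$ be the space of $L^2$ holomorphic $n$-forms on $D$, and $\mathcal K_D$ its kernel. Then $\omega=i\partial\bar\partial\log\mathcal K_D(z,z)$. By homogeneity, the determinant of this metric is a constant multiple of $\mathcal K_D(z,z)$.

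**Proposition 4.2.** *There are open sets $\Omega_j\subset X_j$ of $R_j$-thick points, with $\operatorname{vol}\Omega_j/\operatorname{vol}X_j\to1$, that have the following property. Choose any points $x_j\in\Omega_j$ and centre $\Gamma_j$ at $x_j$. Then:*

1. *every $f\in H_D$ is a locally uniform limit of forms $\sigma^{(j)}\in H_j$ with $\|\sigma^{(j)}\|\le\|f\|$;*
2. *$\mathcal K_j\to\mathcal K_D$ locally uniformly on $D\times D$, with all derivatives.*

*Proof.* Choose positive numbers $\epsilon_j\to0$ with $\dim V_j'\le\epsilon_j^2\operatorname{vol}X_j$. Let $e_j'$ be the density of $V_j'$. Define $\Omega_j$ as the set of $R_j$-thick points $x$ with
$$\int_{B(x,1)}e_j'<\epsilon_j.$$
By (2.2) and Markov's inequality, its complement has relative volume at most $\theta_{\Gamma_j}(R_j)+C\epsilon_j$.

(1) Multiply $f$ by a cutoff with values in $[0,1]$ that is supported in $B(o,R_j)$, equals $1$ on $B(o,R_j/2)$, and has gradient $O(1/R_j)$. This gives a form $f_j$ on $X_j$ with $\|f_j\|\le\|f\|$ and $\mathcal E(f_j)\le C\|f\|^2R_j^{-2}$.

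Decompose it orthogonally as
$$f_j=\sigma^{(j)}+u_j+u_j',$$
where $\sigma^{(j)}\in H_j$, $u_j\in V_j'$, and $u_j'$ has spectrum in $(t_j,\infty)$. Then
$$\|u_j'\|^2\le \frac{\mathcal E(f_j)}{t_j}\to0,\qquad \int_{B(o,1)}|u_j|^2\le\|f\|^2\int_{B(o,1)}e_j'\to0 .$$
Hence $\sigma^{(j)}\to f$ in $L^2(B(o,1))$. The forms $\sigma^{(j)}$ are bounded in $L^2(B(o,R_j))$. Montel's theorem and the identity theorem give locally uniform convergence on $D$.

(2) The value $\mathcal K_j(z,z)$ is the maximum of $|a(z)|^2$ over forms $a\,dz\in H_j$ of norm at most $1$. These forms are locally uniformly bounded, and their limits lie in the unit ball of $H_D$. So $\limsup\mathcal K_j(z,z)\le\mathcal K_D(z,z)$. Part (1) gives $\liminf\mathcal K_j(z,z)\ge\mathcal K_D(z,z)$.

The kernels are locally uniformly bounded and holomorphic in $(z,\bar w)$. Such functions are determined by their values on the diagonal, so Montel's theorem finishes the proof. ∎

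The points $x_j$ are arbitrary. Therefore any invariantly defined continuous expression in a finite jet of $\mathcal K_j$ along the diagonal converges, *uniformly on $\Omega_j$*, to its value for $\mathcal K_D$.

## 5. The canonical map

From now on the $\Gamma_j$ are also arithmetic. We often omit the index $j$. The symbol $o(1)$ refers to $j\to\infty$, and constants $C$ may now depend on $j$.

Choose a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index $q$, contained in $G$. Let $\overline{X'}$ be a smooth projective toroidal compactification of $X'=\Gamma'\backslash D$ with normal crossing boundary $\Delta$, possibly empty [AMRT]. Put $L=K_{\overline{X'}}+\Delta$.

We use the following results of Mumford [Mum, §3]. The bundle $L$ is nef and big, and $L^n=q\,\mathrm v(\Gamma)$. If $|\cdot|_0$ is a smooth metric on $L$, then the metric induced by $\omega$ on $L|_{X'}$ satisfies
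$$|\cdot|=e^{u}|\cdot|_0,\qquad e^{|u|}\le C\big(1+\big|\log|s_\Delta|\big|\big)^C,\tag{5.1}$$
where $|s_\Delta|$ is a smooth norm of the section defining $\Delta$.

The $L^2$ norm of an $n$-form does not depend on the metric, and $L^2$ holomorphic $n$-forms extend across proper analytic subsets. So for every smooth projective model $Y$ of $X$,
$$H=H^0(Y,K_Y)\subset H^0(\overline{X'},K_{\overline{X'}}).$$
The density of $H$ tends to $b_D$ uniformly on $\Omega$. This proves the bound on $p_g$ in Theorem C.

Let $s=(s_l)$ be a finite family of $\Gamma$-invariant sections of $K_D^{\otimes p}$, not all zero, that extend to sections of $pL$. Write $s_l=b_l\,(dz)^{\otimes p}$, and away from the common zeros put
$$\Theta(s)=i\partial\bar\partial\log\sum_l|b_l|^2\ \ge 0.$$
This is the pullback of the Fubini–Study form. On a resolution $Y'\to\overline{X'}$ of the base ideal we have $pL=M+E$, with $M$ base point free and $E$ effective. Since $M$ and $L$ are nef,
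$$q\int_X(\Theta(s)/2\pi)^n=M^n\le M^{n-1}\cdot pL\le p^nL^n=p^nq\,\mathrm v(\Gamma).\tag{5.2}$$

Let $\sigma=(\sigma_l)$ be an orthonormal basis of $H$, and $\Phi$ the canonical map. By Proposition 4.2, $|\Theta(\sigma)-\omega|\to0$ uniformly on $\Omega$. Thus for large $j$ the map $\Phi$ is defined and immersive on $\Omega$, and
$$\int_\Omega(\Theta(\sigma)/2\pi)^n=(1+o(1))\,\mathrm v(\Gamma).\tag{5.3}$$

**Lemma 5.1.** *For large $j$, the map $\Phi$ is injective on $\Omega$.*

*Proof.* For $x\in\Omega$, let $P_x\in H$ be a unit vector orthogonal to the forms vanishing at $x$. Suppose that, along a subsequence, there are distinct points $x_j,y_j\in\Omega_j$ with the same image. Then $P_{x_j}$ and $P_{y_j}$ agree up to a phase.

After centring at $x_j$, the form $P_{x_j}$ converges, up to phase, to the unit vector
$$\mathcal K_D(\cdot,o)\,\mathcal K_D(o,o)^{-1/2}dz\in H_D.$$
So there is $R=R(D)$ such that, for large $j$, more than half of the $L^2$ mass of $P_{x_j}$ lies within distance $R$ of $x_j$. The same holds for $y_j$. The two balls must meet. Hence, with $\Gamma_j$ centred at $x_j$, the point $y_j$ has a lift in $B(o,2R)\setminus\{o\}$.

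Apply Proposition 4.2(1) to $dz,z_1dz,\dots,z_ndz$. Taking ratios gives maps to $\mathbb C^n$ that factor through $\Phi$ and converge locally uniformly to the inclusion $D\subset\mathbb C^n$. For large $j$ they are injective on the compact ball $\overline{B(o,2R)}$. This is a contradiction. ∎

Let $\Sigma$ be the closure of the canonical image. Lemma 5.1 and (5.3) give
$$\deg\Sigma\ge(1-o(1))\,\mathrm v(\Gamma).$$
On the other hand, (5.2) gives $\deg\Phi\cdot\deg\Sigma\le\mathrm v(\Gamma)$. Hence $\deg\Phi=1$ for large $j$, which proves **(a)**.

Since $\overline{X'}\dashrightarrow Y$ has degree $q$, we also have
$$\deg\Sigma\le\operatorname{vol}(K_Y)\le q^{-1}\operatorname{vol}(K_{\overline{X'}})\le q^{-1}L^n=\mathrm v(\Gamma).$$
This proves the volume assertion of Theorem C.

## 6. Hyperbolicity

We multiply $\omega$ by a small power of the norm of a modular form, so that the product is bounded on $Y$ and still negatively curved. This device is used in [Nad, RT, CRT]. The new point is the construction of the modular form.

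For $I=\{l_0<\dots<l_n\}$, define the Wronskian
$$W_I=\det\big(a_{l},\,\partial_1a_l,\dots,\partial_na_l\big)_{l\in I}\,(dz)^{\otimes(n+2)}.$$
The construction is independent of coordinates. So $W_I$ is $\Gamma$-invariant and extends to a section of $(n+2)K_{\overline{X'}}$. Put $|W|^2=\sum_I|W_I|^2$, with norms induced by $\omega$.

As sections of powers of $L$, the $\sigma_l$ and the $W_I$ vanish on $\Delta$. By (5.1),
$$|\sigma_l|,\quad |W|\quad\text{and}\quad e^{au}|W|_0\ \ (\text{for each } a\in\mathbb R)\quad\text{are bounded}.\tag{6.1}$$
Cauchy's estimates on the homogeneous space $D$ show that $|\nabla\sigma_l|$ is bounded too.

**Lemma 6.1.** *Fix a rational number $\epsilon>0$. For large $j$ there are $m\geq1$ and a nonzero $\Gamma$-invariant section $s$ of $K_D^{\otimes m}$, with algebraic zero set in $X$, such that*
$$|s|^{\epsilon/m}\le C|W|.$$

*Proof.* By the Cauchy–Binet formula, the sum of the squared absolute values of the coefficients of the $W_I$ is
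$$\mathcal K_j(z,z)^{n+1}\det\big(\partial_a\bar\partial_b\log\mathcal K_j(z,z)\big).$$
For $\mathcal K_D$ this expression is a constant multiple of $\mathcal K_D(z,z)^{n+2}$. Hence $|\Theta(W)-(n+2)\omega|\to0$ uniformly on $\Omega$.

Write $(n+2)L=M+E$ as in (5.2), for the family $W$. Put $\alpha=M/(n+2)$. Then there are $\eta_j\to0$ such that
$$(1-\eta_j)L^n\le\alpha^n\le\alpha^{n-1}\cdot L\le L^n .$$

Let $\tau$ be the largest number for which $\alpha-\tau L$ is pseudo-effective. For $n\ge2$, Diskant's inequality for big and nef classes [BFJ, Theorem F] states that
$$(\alpha^{n-1}\cdot L)^{\frac n{n-1}}-(\alpha^n)(L^n)^{\frac1{n-1}}\ \ge\ \Big((\alpha^{n-1}\cdot L)^{\frac1{n-1}}-\tau\,(L^n)^{\frac1{n-1}}\Big)^n .$$
Dividing by $(L^n)^{n/(n-1)}$ gives
$$\tau\ge(1-\eta_j)^{1/(n-1)}-\eta_j^{1/n}.$$
For $n=1$ we have $\tau\ge1-\eta_j$ directly.

For large $j$ we therefore have $\tau>\tau':=1-\epsilon/(2n+4)$. It follows that
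$$(n+2)(\alpha-\tau'L)=\tfrac\epsilon2L-E$$
is big. So some multiple $m'L$ has a nonzero section $s'$ whose divisor on $Y'$ is at least $(2m'/\epsilon)E$.

On $Y'$, the function $|W|_0$ is comparable to a smooth norm of the section defining $E$. Thus $|s'|_0^{\epsilon/m'}\le C|W|_0^2$. By (6.1),
$$|s'|^{\epsilon/m'}\le Ce^{\epsilon u}|W|_0^2=C\,|W|\cdot e^{(\epsilon-n-2)u}|W|_0\le C|W| .$$
Finally, $|W|$ is $\Gamma$-invariant, so we may take $s=\prod_{\gamma\in\Gamma/\Gamma'}\gamma^*s'$ and $m=qm'$. ∎

Choose the smooth projective model $Y$ so that $\Phi$ is a morphism, and fix a Kähler metric $\omega_Y$ on it. Let $Y^\circ$ be a dense Zariski open set common to $Y$ and $X$, over which $D\to X$ is unramified and $s\ne0$. Put $Z=Y\setminus Y^\circ$.

**Lemma 6.2.** *On $Y^\circ$ we have $|W|^2\omega\le C\omega_Y$.*

*Proof.* By compactness it suffices to work near one point of $Y$. Since $\Phi$ is a morphism, we can renumber so that all the ratios $f_l=\sigma_l/\sigma_0$ are holomorphic there. After shrinking the neighbourhood, $|f_l|$ and $|df_l|_{\omega_Y}$ are bounded.

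The $K$-valued $1$-forms
$$\alpha_l=\sigma_0\otimes df_l=\nabla\sigma_l-f_l\nabla\sigma_0$$
have bounded $\omega$-norm. For a holomorphic tangent vector $\xi$ they also satisfy
$$|\alpha_l(\xi)|=|\sigma_0|\,|df_l(\xi)|\le C|\xi|_{\omega_Y}.$$
Expanding the determinant gives
$$W_I=\sigma_0\otimes\sum_{k=0}^n(-1)^kf_{l_k}\,\alpha_{l_0}\wedge\dots\wedge\widehat{\alpha_{l_k}}\wedge\dots\wedge\alpha_{l_n}.$$
Regard $W_I$ as an $n$-form with values in $K^{\otimes(n+1)}$, and contract it with $\xi$. Since it has top degree,
$$|W_I|\,|\xi|_\omega\le C|\iota_\xi W_I|\le C\max_l|\alpha_l(\xi)|\le C|\xi|_{\omega_Y}.\qquad ∎$$

The metric $\omega$ has nonpositive bisectional curvature, and its holomorphic sectional curvature is bounded above by a negative constant. Both properties pass to complex submanifolds. So there is $\kappa=\kappa(D)>0$ such that
$$\operatorname{Ric}(\omega|_V)\le-\kappa\,\omega|_V$$
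for every immersed complex submanifold $V$ of positive dimension.

Fix a rational number $\epsilon\in(0,\kappa/(2n)]$, take $s$ from Lemma 6.1, and define a Hermitian metric on $Y^\circ$ by
$$h=|s|^{2\epsilon/m}\,\omega .$$
By (6.1) and the two lemmas,
$$h\le C\omega,\qquad h\le C\omega_Y .\tag{6.2}$$

Let $\nu:V\to Y$ be a holomorphic map from a connected complex manifold of dimension $d\geq 1$. Suppose that, outside a proper analytic subset, it is an immersion into $Y^\circ$. In local coordinates write $(\nu^*h)^d$ as $e^\psi$ times the Euclidean volume form.

On $Y^\circ$ we have $i\partial\bar\partial\log|s|^2=-m\omega$. So outside that analytic subset,
$$i\partial\bar\partial\psi=-\operatorname{Ric}(\nu^*\omega)-d\epsilon\,\nu^*\omega\ \ge\ \tfrac\kappa2\,\nu^*\omega\ \ge\ c'\,\nu^*h,\tag{6.3}$$
where $c'>0$ does not depend on $\nu$. By (6.2), $\psi$ is locally bounded above on $V$. It therefore extends as a plurisubharmonic function.

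**Proof of (b).** Let $V$ be a resolution of a positive-dimensional irreducible subvariety not contained in $Z$. The weights $\psi$ define a singular metric on $K_V$. Its curvature current is positive, and is smooth and strictly positive on a nonempty open set. A line bundle with such a metric on a projective manifold is big [Bou, Theorem 1.2]. So $V$ is of general type.

**Proof of (c).** Let $V$ be the unit disc, and let $\nu$ be nonconstant with image not contained in $Z$. The inequality $i\partial\bar\partial\psi\ge c'\nu^*h$ then holds on the whole disc in the sense of currents. The Ahlfors–Schwarz lemma for subharmonic weights [Dem, Lemma 3.2] bounds $\nu^*h$ by a multiple of the Poincaré metric that depends only on $c'$.

Choose a continuous function $\chi:Y\to[0,1]$ vanishing exactly on $Z$. By (6.2), $\chi h$ extends by zero to a continuous pseudometric on $Y$, positive definite outside $Z$. It satisfies the same bound on every holomorphic disc. So the Kobayashi pseudodistance dominates a multiple of its length pseudodistance. The latter is positive for any two distinct points that do not both lie in $Z$.

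This completes the proof of Theorem C. ∎

## 7. Proof of Theorem A

We use three results.

* **[ABB, Theorem 1.5].** If $G$ has property (T) and real rank at least two, every sequence of pairwise non-conjugate irreducible lattices in $G$ is BS-convergent.
* **[FHR, Theorem A].** Every sequence of pairwise non-conjugate irreducible congruence arithmetic lattices in $G$ is BS-convergent. This applies in particular to maximal arithmetic lattices.
* **[MY, Theorem 1].** Let an irreducible lattice in a group $G$ of real rank at least two act ergodically on a standard probability space, preserving the measure. Then almost every stabilizer has finite index or is central. For our $G$, central means trivial.

**Lemma 7.1.** *Let $\Gamma_j\subset G$ be pairwise non-conjugate lattices as in Theorem A. Then a subsequence is BS-convergent.*

*Proof.* If $D$ is irreducible of rank at least two, use [ABB]. If $D$ is a ball, use [FHR].

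Suppose $D$ is reducible, and choose maximal lattices $\Lambda_j\supset\Gamma_j$. We have $\theta_{\Gamma_j}\le\theta_{\Lambda_j}$. So [FHR] applies if the $\Lambda_j$ represent infinitely many conjugacy classes. Otherwise we may assume that $\Lambda_j=\Lambda$ is fixed. Since $\Lambda$ is finitely generated, $[\Lambda:\Gamma_j]\to\infty$.

Let $\mu_j$ be the law of a uniformly chosen $\Lambda$-conjugate of $\Gamma_j$, and pass to a weak limit $\mu$. A finite-index subgroup $\Lambda'\subset\Lambda$ is finitely generated, so the set of subgroups containing it is open and closed. This set has $\mu_j$-measure zero for large $j$. There are countably many such $\Lambda'$, so $\mu$-almost every subgroup has infinite index.

Every invariant random subgroup is the stabilizer distribution of a probability preserving action [AGV]. By [MY] and ergodic decomposition, $\mu$ is concentrated on the trivial subgroup.

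Now $\theta_{\Gamma_j}(R)$ is the average, over $x$ in a fundamental domain for $\Lambda$, of the $\mu_j$-probability of meeting the finite set
$$\{\gamma\in\Lambda\setminus\{1\}:d(x,\gamma x)\le2R\}.$$
It tends to zero by dominated convergence. ∎

**Lemma 7.2.** *Let $\Gamma_j\subset A$ be lattices. If the sequence $\Gamma_j\cap G$ is BS-convergent, so is $\Gamma_j$.*

*Proof.* Let $\mu_j$ be the law of $g^{-1}\Gamma_jg$, for a random $g\in\Gamma_j\backslash A$, on the compact Chabauty space of closed subgroups $F\subset A$. Let $\mu$ be any limit point.

The hypothesis implies that $F\cap G=\{1\}$ for $\mu$-almost every $F$. Hence $|F|\le[A:G]$, and
$$\int\sum_{a\in F}\delta_a\,d\mu(F)$$
is a finite conjugation-invariant measure on $A\subset\operatorname{End}(\mathfrak g)$.

Conjugation by a unipotent one-parameter subgroup has polynomial orbits. By Poincaré recurrence it fixes almost every point of this measure. Finitely many such subgroups generate $G$, whose centralizer in $A$ is trivial. Thus $\mu$ is concentrated on the trivial subgroup.

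The subgroups meeting the compact set $\{a\in A\setminus G:d(o,ao)\le2R\}$ form a closed set that does not contain the trivial subgroup. Its $\mu_j$-measure therefore tends to zero. Together with the hypothesis, this gives $\theta_{\Gamma_j}(R)\to0$. ∎

*Proof of Theorem A.* There are finitely many domains of dimension $n$. If the theorem fails, one of them admits infinitely many pairwise non-conjugate exceptional lattices $\Gamma_j$.

A lattice of $G$ has finite index in its normalizer in $A$. So it equals $\Gamma\cap G$ for only finitely many $\Gamma$. Passing to a subsequence, we may assume that the groups $\Gamma_j\cap G$ are pairwise non-conjugate. By Lemmas 7.1 and 7.2, a further subsequence of the $\Gamma_j$ is BS-convergent. This contradicts Theorem C. ∎

## 8. Proof of Corollary B

All the domains here are irreducible of rank at least two. Part (2) is a special case of Theorem A. For the other parts we must check that each conjugacy class of groups arises only finitely often.

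**Lemma 8.1.** *Let $\Lambda$ be a free $\mathbb Z$-module of finite rank, and let $\Gamma\subset\mathrm{GL}(\Lambda)$ act absolutely irreducibly. Up to real scalars, $\Gamma$ preserves only finitely many full lattices in $\Lambda\otimes\mathbb R$.*

*Proof.* By Burnside's theorem, the $\mathbb Z$-span of $\Gamma$ contains $k\operatorname{End}(\Lambda)$ for some integer $k\geq1$. Let $\Lambda'$ be an invariant lattice and put $\Lambda''=\operatorname{End}(\Lambda)\Lambda'$. Then $k\Lambda''\subset\Lambda'\subset\Lambda''$. So $\Lambda''$ is a lattice stable under $\operatorname{End}(\Lambda)$, and hence a real multiple of $\Lambda$. Only finitely many groups lie between $k\Lambda''$ and $\Lambda''$. ∎

By Borel density, the lemma applies to the symplectic group of a polarized lattice and to $\mathrm O^+(\Lambda)$. Both groups contain $-1$, so they are determined by their images in $A$. Each $A$-conjugacy class is a finite union of $G$-conjugacy classes, and elements of $G$ lift to real isometries.

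Each conjugacy class therefore comes from only finitely many types $(1,d_2,\dots,d_g)$, or from only finitely many quadratic lattices up to scaling. Theorem A now gives (a)–(c), with finitely many exceptions, for each fixed $g\geq2$ and each fixed $n\geq3$. This includes the spaces $\mathcal A_t$.

Part (3) follows because every polarization type gives general type when $g\ge16$ [Tai]. Part (4) follows because only finitely many lattices, over all $n\ge21$, fail to give general type [Ma, Theorem 1.1].

Finally, $\mathcal A_t^*$ is the quotient by a normal extension $\Gamma_t^*$ of the paramodular group $\Gamma_t$, and $\Gamma_t^*/\Gamma_t$ is an elementary abelian $2$-group [GH]. A finitely generated group has only finitely many normal subgroups with such a quotient. So each conjugacy class contains $\Gamma_t^*$ for only finitely many $t$, and part (1) follows. ∎
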